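\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Id}{\mathbb I}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\BB}{\mathcal B}
\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\mathcal M}
\newcommand{\CC}{\mathcal C}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Finite time blow-up for the full Navier--Stokes and $Q$-tensor system
with order-dependent viscosity in $3D$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that smooth solutions of the three dimensional Beris--Edwards system can
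become singular in finite time when the viscosity depends on the order tensor.
The elastic energy is the one-constant energy and there is no external force.
For every nonzero alignment parameter $\xi$, with at most one exception, and
every sufficiently large coupling constant, we construct a smooth, bounded,
uniformly positive and frame-indifferent viscosity $\nu(Q)$, and smooth periodic
data whose solution blows up at the self-similar rate. The order tensor stays
uniformly inside the physical range, but it loses continuity, and the velocity
becomes unbounded. The case of constant viscosity is not decided.

\smallskip
\noindent{\bf AMS subject classification:} 35B44, 35C06, 35Q35, 76A15.
\end{abstract}

\section{Introduction}

This paper concerns the formation of singularities in the Beris--Edwards model
\cite{BE} of nematic liquid crystals. The unknowns are the velocity $u$ and the
order tensor $Q$, which takes values in the space $S_0$ of symmetric traceless
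$3\times3$ matrices. A tensor is called physical if its eigenvalues lie in
$(-\frac13,\frac23)$. On the torus $\T^3=\R^3/\mathbb Z^3$ the equations are
\begin{align}
u_t+u\cdot\nabla u-\nabla\cdot(2\nu(Q)D)+\nabla P&=\lambda\nabla\cdot(\tau+\sigma),
\label{ns}\\
\nabla\cdot u&=0,\\
Q_t+u\cdot\nabla Q-S(\nabla u,Q)&=\Gamma H.\label{qe}
\end{align}
Here $\lambda,\Gamma>0$, and $D$, $\Omega$ denote the symmetric and skew parts of
$\nabla u$. The free energy and the molecular field are
\begin{gather*}
\mathcal F(Q)=\int\Big(\frac L2|\nabla Q|^2+\frac a2\tr Q^2-\frac b3\tr Q^3
+\frac c4(\tr Q^2)^2\Big)dx,\\
H=L\Delta Q+H_B(Q),\qquad H_B(Q)=-aQ+b\big(Q^2-\tfrac13\tr(Q^2)\Id\big)-cQ\tr Q^2,
\end{gather*}
with $L,c>0$. Writing $Q_+=Q+\frac13\Id$, the coupling terms are
\begin{gather*}
S(\nabla u,Q)=(\xi D+\Omega)Q_++Q_+(\xi D-\Omega)-2\xi Q_+\tr(Q\nabla u),\\
\tau=-\xi(Q_+H+HQ_+)+2\xi Q_+\tr(QH)-L\nabla Q\odot\nabla Q,\qquad\sigma=QH-HQ,
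\end{gather*}
where $\xi\in\R$ is the flow alignment parameter. As in the work of Abels,
Dolzmann and Liu \cite{ADL14,ADL16}, the viscosity may depend on $Q$. We call
$\nu\in C^\infty(S_0)$ \emph{admissible} if it is positive, constant outside a
compact set, and frame-indifferent: $\nu(OQO^T)=\nu(Q)$ for all $O\in O(3)$.

Let us describe what is known. For constant viscosity, Paicu and Zarnescu
\cite{PZ11,PZ12} obtained global weak solutions, and global regularity in the
plane, when $|\xi|$ is small. Cavaterra, Rocca, Wu and Xu \cite{CRWX} proved that
on the two dimensional torus strong solutions are global for every $\xi$, are
bounded uniformly in time, and converge to equilibria. In three dimensions there
are global weak solutions \cite{ADL14,ZSX}, local strong solutions
\cite{ADL14,ADL16,HHW}, and a partial regularity theory for $\xi=0$ \cite{DHW}.
These works leave open whether three dimensional strong solutions are global.

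Singularities have been constructed for the simplified Ericksen--Leslie system
\cite{HLLW,LLWWZ}. They come from the constraint $|n|=1$ on the director, as in
the harmonic map flow. The $Q$-tensor theory has no such constraint, and without
flow its solutions are smooth for all time. Blow-up for the Navier--Stokes
equations with a smooth external force was announced in 2026 \cite{OA}; see also
\cite{LR}. Without a force, those equations have no nontrivial backward
self-similar solutions in the natural classes \cite{NRS,Ts}.

We prove that global regularity fails for the unforced system
\eqref{ns}--\eqref{qe}. For a suitable admissible viscosity, the scale-invariant
part of the system has a smooth backward self-similar solution
(Theorem \ref{thm1}). This solution is the blow-up profile of smooth physical
solutions on $\T^3$, for any bulk coefficients (Theorem \ref{thm2}). The a priori
bound of \cite{CRWX} holds for every admissible viscosity (Remark \ref{rem2d}),
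so the dimension is essential.

The mechanism is the collapse of a very viscous droplet, inside which $Q$ differs
from its value in the surrounding fluid. The elastic energy is proportional to the
radius, so the droplet shrinks. The viscosity is read off from the eigenvalues of
$Q$, so the viscous region shrinks with it. If the surrounding fluid offers no
resistance, we find an almost explicit self-similar collapse for the linearized
equations. If it has a small viscosity $\delta^2$, the value of $Q$ around the
droplet drifts at a relative rate of order $\delta$ in logarithmic time. A similar
drift prevents a melting ice ball from being self-similar \cite{HV}. We show that,
at amplitude $\eps$, the quadratic terms of \eqref{qe} produce a second drift, of
relative rate $(c_1+\xi c_2)\eps$ with $c_2\ne0$. The two drifts cancel for a
suitable $\eps$ of order $\delta$.

Two ideas are taken from earlier work. Building a self-similar solution with
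prescribed coefficients, and then writing the coefficients as functions of the
solution, is the method of the counterexamples to regularity for parabolic
systems; see Star\'a and John \cite{SJ} and Mooney \cite{Mo}. There the whole
diffusion tensor is free. Here only one scalar function of the eigenvalues is free,
and it does not appear in the equation for $Q$. The passage from a profile to a
solution of the Cauchy problem, by a topological choice of finitely many
parameters, follows the strategy of \cite{BK,MZ,MRRS}.

Section 2 contains the notation and the main results. Section 3 treats the
droplet and the viscosity law. The self-similar solution is constructed in
Section 4, and the periodic solution in Section 5. Two explicit computations are
given in the Appendix.

\section{Preliminaries and Main Results}

\subsection{Notations}

We write $(\nabla u)_{ij}=\partial_ju_i$, $(\nabla\cdot\sigma)_i=\partial_j\sigma_{ij}$,
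$A:B=A_{ij}B_{ij}$, $(\nabla Q\odot\nabla Q)_{ij}=\partial_iQ:\partial_jQ$ and
$(\Delta Q:\nabla Q)_i=\Delta Q:\partial_iQ$. The symmetric and skew gradients of
a vector field $U$ are $D(U)$ and $\Omega(U)$. On $\R^3$ we put
$\Lambda=y\cdot\nabla$ and $\langle y\rangle=(1+|y|^2)^{1/2}$. We use spherical
coordinates $(r,\theta,\varphi)$ and set $\kappa=\cos^2\theta$. The distance to
the $y_3$-axis is $\rho$.

Let $\PP$ be the Leray projection. On $S_0$-valued fields,
\[
\Pi\Sigma=2D(\Delta^{-1}\PP\nabla\cdot\Sigma)
\]
is the orthogonal projection onto symmetric gradients of divergence-free fields.
It commutes with $\Delta$, $\Lambda$ and rotations. Its symbol has rank two in the
five dimensional space $S_0$. By Schur's lemma, the mean of the symbol over all
directions is therefore $\frac25$ times the identity.

A field is called \emph{equivariant} if it is invariant, as a tensor field, under
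all orthogonal maps that preserve the $y_3$-axis. Equivariant vector fields are
odd and have no swirl. Equivariant $S_0$-valued fields are even, and the constant
ones are the multiples of
\[
E=\operatorname{diag}(-1,-1,2).
\]
We denote by $J_1,J_2,J_3$ the Lie derivatives along the infinitesimal rotations.

\subsection{Basic energy law and local solutions}

For traceless $A$ write $S(A,Q)=\BB(Q)A$, and let $\BB(Q)^*$ be the adjoint map.
Direct multiplication gives $(\tau+\sigma+L\nabla Q\odot\nabla Q):A=-S(A,Q):H$.
Hence, up to a gradient,
\begin{equation}\label{force}
\nabla\cdot(\tau+\sigma)=-\nabla\cdot(\BB(Q)^*H)-L\Delta Q:\nabla Q,
\end{equation}
and smooth solutions satisfy
\[
\frac d{dt}\Big(\frac12\|u\|_{L^2}^2+\lambda\mathcal F(Q)\Big)
=-\int\big(2\nu(Q)|D|^2+\lambda\Gamma|H|^2\big)dx .
\]
The terms containing $\BB$ and $\BB^*$ also cancel at top order when the equations
are differentiated and tested with $\partial^\beta u$ and
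$-\lambda L\Delta\partial^\beta Q$. Let $V=(u,\sqrt{\lambda L}\,\nabla Q)$ and
$m\geq3$. The Korn and Moser inequalities give
\[
\frac d{dt}\big(\|V\|_{H^m}^2+\|Q\|_{L^2}^2\big)+C^{-1}\|\nabla V\|_{H^m}^2
\le C_m(\|Q\|_{L^\infty},\|V\|_{W^{1,\infty}})\big(\|V\|_{H^m}^2+\|Q\|_{L^2}^2\big).
\]
Thus the classical energy method applies. Smooth periodic data have a unique
maximal smooth solution. It depends continuously on the data, and it can be
continued as long as $(u,Q)$ is bounded in $H^3\times H^4$.

\subsection{Main results}

\begin{theorem}[Backward self-similar solution]\label{thm1}
There is a number $\xi_*$ with the following property. Let
$\xi\in\R\setminus\{0,\xi_*\}$, and let $\Gamma^2L/\lambda$ be sufficiently small,
depending only on $\xi$. Then there are an admissible viscosity $\nu$ and smooth
nonconstant fields $\bar U$, $\bar Q$ on $\R^3$ such that
\[
u=\frac1{\sqrt{-t}}\,\bar U\Big(\frac x{\sqrt{-t}}\Big),\qquad
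Q=\bar Q\Big(\frac x{\sqrt{-t}}\Big)
\]
solve \eqref{ns}--\eqref{qe} with $H=L\Delta Q$ in $\R^3\times(-\infty,0)$.
Moreover $\|\bar Q\|_{L^\infty}\le C_\xi(\Gamma^2L/\lambda)^{1/4}\le\frac1{12}$,
and $\bar V=(\bar U,\nabla\bar Q)$ satisfies
\begin{equation}\label{class}
\bar V\in L^6,\qquad\nabla\bar V\in H^8,\qquad\langle y\rangle\nabla^2\bar V\in H^6 .
\end{equation}
\end{theorem}

\begin{theorem}[Finite time blow-up]\label{thm2}
Let $\xi,\lambda,\Gamma,L,\nu$ be as in Theorem \ref{thm1}, and let $a,b\in\R$,
$c>0$. There are data $(u_0,Q_0)\in C^\infty(\T^3)$ for which the smooth solution
of \eqref{ns}--\eqref{qe} has a finite maximal time $T$. It satisfies
$|Q|\le2\|\bar Q\|_{L^\infty}\le\frac16$ on $\T^3\times[0,T)$. As $t\to T$,
\[
\sqrt{T-t}\,u(y\sqrt{T-t},t)\to\bar U(y),\qquad Q(y\sqrt{T-t},t)\to\bar Q(y)
\]
locally uniformly in $y$, and each of
\[
\sqrt{T-t}\,\|u\|_{L^\infty},\qquad\sqrt{T-t}\,\|\nabla Q\|_{L^\infty},\qquad
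\sqrt{T-t}\,\big(\|\nabla u\|_{L^2}^2+\lambda\|H\|_{L^2}^2\big)
\]
has a finite positive limit. In particular, $Q$ has no continuous extension to the
point $(x,t)=(0,T)$.
\end{theorem}

\begin{remark}\label{rem2d}
In two dimensions, the quantity $\mathcal A=\|\nabla u\|_{L^2}^2+\lambda\|H\|_{L^2}^2$
is bounded in \cite{CRWX} by means of a differential inequality (Proposition 3.1
there). An admissible viscosity adds one term to that computation. It is bounded by
$C\|\nabla Q\|_{L^4}\|\nabla u\|_{L^4}\|\Delta u\|_{L^2}
\le\epsilon\|\Delta u\|_{L^2}^2+C_\epsilon\mathcal A(1+\mathcal A)$.
So the same inequality holds, and $\mathcal A$ stays bounded.
\end{remark}

\begin{remark}
The viscosity is produced by the proof. It depends on $\xi,\lambda,\Gamma,L$, and
the ratio of its maximum to its minimum is large. We prove nothing about constant
viscosity or about $\xi=0$. The value $\xi_*$ is excluded only because a
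coefficient in our expansion vanishes there.
\end{remark}

\section{The Viscous Droplet}

\subsection{Profile equations}

Let $\gamma>0$ and $\eps\ne0$ be parameters, and put $\alpha=2\xi/3$ and
$\ell^2=\Gamma L/\gamma$. We look for
\begin{equation}\label{scal}
u=\frac{\eps\ell}{\sqrt{-t}}\,U(y),\quad Q=\eps\alpha\,q(y),\quad
y=\frac x{\ell\sqrt{-t}},\quad
\nu(Q)=\frac{\lambda\alpha^2\gamma}{2\Gamma}(\delta^2+\mu),\quad
\delta^4=\frac{2\Gamma^2L}{\lambda\alpha^2\gamma^2}.
\end{equation}
Let $\LL=\frac12\Lambda-\gamma\Delta$. By \eqref{force}, the system with
$H=L\Delta Q$ becomes $\nabla\cdot U=0$ and
\begin{align}
\LL q-D(U)&=\eps N_1,\label{p1}\\
\tfrac12\delta^4(1+\Lambda)U-\delta^2\Delta U+2\PP\nabla\cdot\Delta q
&=\PP\nabla\cdot\Sigma+\eps N_2,\label{p2}\\
\Sigma&=2\mu D(U),\label{p3}
\end{align}
where
\begin{gather*}
N_1=\MM(q)\nabla U-U\cdot\nabla q,\qquad
N_2=-\PP\big[\delta^4U\cdot\nabla U+2\nabla\cdot(\MM(q)^*\Delta q)+2\Delta q:\nabla q\big],\\
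\MM(q)\nabla U=\Omega q-q\Omega+\xi\big(Dq+qD-\tfrac23(q:D)\Id\big)-2\xi\alpha\eps(q:D)q .
\end{gather*}

In this section we solve \eqref{p1}--\eqref{p3} with $\delta=\eps=0$. Nothing in
this problem depends on $\xi$. Let $\mathcal H^n$ be the space of equivariant
$\Sigma\in H^n(\R^3,S_0)$ supported in $\overline B_{3/2}$. For a constant $K$,
fixed in Lemma \ref{label}, set
\[
e_\Sigma=\tfrac12\Delta^{-1}\Pi\Sigma,\qquad q_\Sigma=KE+e_\Sigma-e_\Sigma(0).
\]
The map $\Sigma\mapsto e_\Sigma$ is a convolution with a kernel homogeneous of
degree $-1$, and it gains two derivatives. Let $U_\Sigma$ be the equivariant
divergence-free field with $D(U_\Sigma)=\LL e_\Sigma$. Then $(q_\Sigma,U_\Sigma)$
solves \eqref{p1} and \eqref{p2}, and it remains to solve
\begin{equation}\label{core}
\Sigma=2\mu\,\LL e_\Sigma .
\end{equation}

\subsection{A solution with radial viscosity}

We first take $\gamma=0$. In this section and in the Appendix, a dot or $\partial$
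denotes the derivative in $s=\log r$. For a radial function $f$ put $g=\dot f$ and
\[
X[f]=(3f+g)Ey-r^{-2}g\,(y\cdot Ey)\,y,\qquad e[f]=D(X[f]).
\]
The field $X[f]$ is divergence-free and $\Lambda e[f]=e[g]$. In cylindrical
coordinates,
\begin{equation}\label{cyl}
e[f]_{\varphi\varphi}=-3(f+\kappa g),\qquad
e[f]_{\rho\rho}=-3\big(f+g+\kappa(1-\kappa)(\dot g-2g)\big).
\end{equation}
Let $\mu$ be radial and $M=r^2\mu/2$. By Lemma \ref{app1}, the equation
$\PP\nabla\cdot(2\Delta e[f]-\mu e[g])=0$ reduces to
\begin{equation}\label{ode}
\begin{aligned}
\ddot g&=A_0-3\dot g-6g,&
\dot A_0&=(M-1)A_0+A_1+32(\dot g+3g),\\
\dot A_1&=A_2-M(22\dot g+30g),\quad&
\dot A_2&=A_2-4A_1-96(\dot g+5g)-M(14\dot g+6g).
\end{aligned}
\end{equation}

\begin{lemma}\label{radial}
For small $h>0$ there are smooth radial functions $\mu_0\ge0$ and $f$ which solve
\eqref{ode} and have the following properties.
\begin{itemize}
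\item[(i)] For $r\le e^{-h}$, $\mu_0$ is a positive constant and $f=r^2/2$.
\item[(ii)] For $e^{-h}\le r\le1$ we have $g=1+o(1)$, $\dot g=2+o(1)$ and
$16-o(1)\le A_0\le C$ as $h\to0$.
\item[(iii)] For $r\ge1$, $\mu_0=0$ and $g$ is a combination of
$r^{-1},r^{-3},r^{-5}$. As $h\to0$ it converges to
\begin{equation}\label{gout}
\beta r^{-1}(1-r^{-2})^2+\tfrac12(7r^{-3}-5r^{-5}),\qquad\text{where }\beta>15 .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
For $M=M_0r^2$, the system \eqref{ode} has the solution
\[
g=r^2,\quad A_0=16r^2,\quad A_1=-112r^2-16M_0r^4,\quad A_2=-224r^2+10M_0r^4 .
\]
For $M=0$, the solutions $g=r^{-1},r^{-3},r^{-5}$ span the invariant subspace
\begin{equation}\label{match}
A_1=-5A_0-31\dot g-75g,\qquad A_2=-A_0+13\dot g+81g .
\end{equation}
We join the two by a thin viscous skin. Take
$M=M_0r^2\psi_0(s/h)+mh^{-1}\psi_1(s/h)$. Here $\psi_0,\psi_1\geq0$ are smooth,
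$\psi_0=1$ on $(-\infty,-1]$, $\psi_0=0$ on $[0,\infty)$, and $\psi_1$ is supported
in $(-1,0)$ with integral one. Continue the first solution across $-h\le s\le0$.
It stays bounded by Gronwall's inequality, and (ii) follows. As $h\to0$, the value
of $(g,\dot g,A_0,A_1,A_2)$ at $s=0$ converges to
\[
\big(1,\ 2,\ 16e^m,\ -112-16M_0-74m,\ -224+10M_0-34m\big),
\]
locally uniformly in $(M_0,m)$. In the limit, \eqref{match} reads
\[
16M_0+74m=80e^m+25,\qquad10M_0-34m=331-16e^m .
\]
Eliminating $M_0$ gives $528e^m=642m+2523$. This equation has a simple root
$m\in(1.9,2)$, and the corresponding $M_0$ is positive. By degree theory,
\eqref{match} can be satisfied at nearby parameters for all small $h$. The limit
values of $g,\dot g,A_0$ give \eqref{gout} with $\beta=2e^m+\frac{19}8>15$.
\end{proof}

Put $\Sigma_0=\mu_0e[g]$. Then $e_{\Sigma_0}=e[f-f(\infty)]$, so $\Sigma_0$ solves
\eqref{core} with $\gamma=0$ and $\mu=\mu_0$. Since $e_{\Sigma_0}$ decays exactly
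like $r^{-1}$, we have $\int\Sigma_0\ne0$. We write $q_0=q_{\Sigma_0}=KE+e[f]$.

\subsection{The viscosity law}

Let $q$ be equivariant with $|q-KE|\le K/10$. Its largest eigenvalue
$\lambda_+(q)$ is simple. We write the other two as $-K-3p_1$ and $-K-3p_2$, where
the first has the azimuthal direction as eigenvector. The next lemma says that
the spectrum of $q$ determines the position wherever the viscosity has to vary.

\begin{lemma}\label{label}
One can fix $h$ small, $K$ large, $d\in(0,\frac14)$ and a neighbourhood
$\mathcal U$ of $q_0$ in the equivariant fields of
$L^\infty(\R^3)\cap C^2(\overline B_2)$ so that the following holds for
$q\in\mathcal U$. Let $\mathcal S=[\frac14,1+d]\times[0,1]$.
\begin{itemize}
\item[(i)] On $\mathcal S$, the map $(r,\kappa)\mapsto(p_1,p_2)$ has nonzero
Jacobian, and $p_1<p_2$ if $\kappa<1$.
\item[(ii)] If the spectra of $q(y_n)$ converge to the spectrum of $q$ at a point
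of $\mathcal S$, then the coordinates $(r,\kappa)$ of $y_n$ converge to that point.
\item[(iii)] $\max(p_1,p_2)<\frac12$ for $r\le\frac14$, and $\max(p_1,p_2)>1$ for
$r\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $w=\dot g-2g$. By \eqref{cyl}, as $K\to\infty$ the functions $p_1,p_2$ of
$q_0$ converge to
\[
p_1=f+\kappa g,\qquad p_2=f+g+\kappa(1-\kappa)w .
\]
The convergence is uniform, and is $C^1$ in $(r,\kappa)$ for $\frac15\le r\le2$.
We first study these limits.

Take $d_0$ small and then $h$ small. On $\frac15\le r\le1+d_0$, Lemma \ref{radial}
shows that $w$ and the negative part of $\dot w=A_0-5\dot g-6g$ are as small as we
wish. Hence $\partial_sp_1$, $\partial_\kappa p_1$, $(p_2-p_1)/(1-\kappa)=g+\kappa w$
and
\[
\partial_\kappa p_1\,\partial_sp_2-\partial_sp_1\,\partial_\kappa p_2
=g\big(g+\dot g+\kappa(1-\kappa)\dot w\big)-(g+\kappa\dot g)(1-2\kappa)w
\]
are positive there. The level sets of $p_1$ in this rectangle are connected
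monotone arcs, and $p_2$ is strictly monotone along them. So $(p_1,p_2)$ is
injective on the rectangle.

In the limit $h\to0$ we have $p_1\le p_2=\frac32r^2$ for $r\le1$. For $r\ge1$,
$\partial_sp_2$ is a convex combination of $g+\dot g$ and
$g+\frac12\dot g+\frac14\ddot g$. With $x=r^{-2}\in(0,1]$, \eqref{gout} gives
\begin{align*}
r(g+\dot g)&=x\big(4\beta(1-x)+10x-7\big)>0,\\
r(4g+2\dot g+\ddot g)&=\beta(3-14x+19x^2)+\tfrac12(49x-95x^2)
\ge\tfrac12(90-371x+475x^2)>0 .
\end{align*}
Thus $p_2$ increases strictly with $r$. Consequently, for $d\ll d_0$ and $h$ small,
the values of $\max(p_1,p_2)$ on $\mathcal S$ are at positive distance from its
values on $\{r\le\frac15\}\cup\{r\ge1+d_0\}$. Also (iii) holds with a margin.

All these inequalities persist for large finite $K$ and for $q$ near $q_0$. Here we
use that a function of $\theta$ which is even about $0$ and $\pi/2$ has $C^1$ norm in
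$\kappa$ bounded by its $C^2$ norm in $\theta$, and that $p_1=p_2$ on the axis by
symmetry.
\end{proof}

On the axis two eigenvalues coincide, so they are not smooth functions of $q$.
Near the axis we therefore let the viscosity depend on $\lambda_+$ alone. Along
the axis, $\lambda_+(q_0)=2K+6(f+g)$ has positive derivative in $r>0$. Hence
$\mu_0=m_0(\lambda_+(q_0))$ there, for a smooth function $m_0\ge0$ on $\R$ which is
locally constant outside the image of $e^{-h}\le r\le1$. Let
$\chi_\eta=\chi_1(\rho/\eta)\chi_2(r)$, where $\chi_1,\chi_2$ are cut-offs with
values in $[0,1]$. We take $\chi_1=1$ near $0$, $\chi_2=1$ on $[\frac34,\frac54]$,
and $\chi_2$ supported in $(\frac12,\frac32)$. For $\mathbf t\in\R^l$ define
\begin{equation}\label{mu}
\mu(y,q,\mathbf t)=(1-\chi_\eta(y))\mu_0(y)+\chi_\eta(y)\,m_0(\lambda_+(q))
+\sum_{i=1}^lt_i\phi_i(y).
\end{equation}
The $\phi_i$ are equivariant smooth functions, chosen in Lemma \ref{onto}, with
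compact support in $\mathcal O=\{\frac14<r<\frac12,\ 0<\kappa<1\}$.

\begin{lemma}\label{law}
After shrinking $\mathcal U$, the following holds for all small $\eta>0$ and
$|\mathbf t|$. For every smooth $q\in\mathcal U$ and every $\delta>0$, there is an
admissible $\hat\nu$ with $\hat\nu(q(y))=\delta^2+\mu(y,q(y),\mathbf t)$ for all
$y\in\R^3$.
\end{lemma}

\begin{proof}
Write $\mu(y)=\mu(y,q(y),\mathbf t)$. If $\mathcal U$, $\eta$ and $|\mathbf t|$ are
small, then $\mu\ge0$, $\mu$ is constant for $r\le\frac14$, and $\mu=0$ for
$r\ge1+d$. Also $\mu=m_0(\lambda_+(q))$ near each point of the axis.

Let $A$ be in the closure of the range of $q$. We find a smooth positive
frame-indifferent function near $A$ which has the required value at every $y$ for
which the spectrum of $q(y)$ is near that of $A$.

Suppose the spectrum of $A$ is attained at a point of $\mathcal S$. By
Lemma \ref{label}(ii), only nearby values of $(r,\kappa)$ matter. If the point is on
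the axis, take $\delta^2+m_0(\lambda_+)$. Otherwise $A$ has simple eigenvalues, so
$p_1,p_2$ are smooth functions of the matrix. By Lemma \ref{label}(i), $\mu$ is
locally a smooth function of $(p_1,p_2)$. This includes $\kappa=0$, because a smooth
even function of $\cos\theta$ is a smooth function of $\kappa$.

If the spectrum of $A$ is not attained on $\mathcal S$, a constant works, by
Lemma \ref{label}(iii). A partition of unity in the variables $(\tr A^2,\tr A^3)$
joins these local functions to each other and to a positive constant.
\end{proof}

\subsection{Persistence of the droplet}

\begin{lemma}\label{onto}
One can choose $\phi_1,\dots,\phi_l$ so that
$(\Sigma,\mathbf t)\mapsto\Sigma-\mu_0\Lambda e_\Sigma-\sum t_i\phi_i\,e[r^2]$ maps
$\mathcal H^0\times\R^l$ onto $\mathcal H^0$.
\end{lemma}

\begin{proof}
The map $\Sigma\mapsto\mu_0\Lambda e_\Sigma$ is compact. Let $\Xi\in\mathcal H^0$ be
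orthogonal to all $\Sigma-\mu_0\Lambda e_\Sigma$, and suppose $\Xi:e[r^2]=0$ in
$\mathcal O$. It suffices to show that $\Xi=0$.

By duality, $\Xi=D(W)$ in $B_{3/2}$, where $W$ is equivariant, divergence-free, and
\begin{equation}\label{adj}
\Delta^2W+\nabla p=-\nabla\cdot(\Lambda+3)(\mu_0D(W)).
\end{equation}
By elliptic regularity $W$ is smooth. In the ball $r<e^{-h}$, $\mu_0$ is constant
and $p$ is harmonic, so $W$ is analytic. Hence $D(W):e[r^2]=0$ in this ball.

The cylindrical components $\rho\rho$, $\varphi\varphi$, $zz$, $\rho z$ of $e[r^2]$,
with $z=y_3$, are
\[
-9\rho^2-9z^2,\qquad-3\rho^2-9z^2,\qquad12\rho^2+18z^2,\qquad3\rho z .
\]
Suppose the component $W_z$ is not identically zero in the ball. Write
$W_z=\rho^{2j}w(z)+O(\rho^{2j+2})$, with $w\not\equiv0$ odd and analytic.
Incompressibility gives $W_\rho=O(\rho^{2j+1})$. The coefficient of $\rho^{2j}$ in
$D(W):e[r^2]$ is then $27z^2w'+6jzw$. So $w=C|z|^{-2j/9}$ for $z>0$, which is
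impossible. Thus $W_z=0$, and hence $W=0$, in the ball.

Since $y\cdot\operatorname{curl}W=0$, the field $W$ is determined by $y\cdot W$. Apply
$y\cdot\operatorname{curl}\operatorname{curl}$ to \eqref{adj}. As $\mu_0$ is radial,
each spherical harmonic coefficient of $y\cdot W$ solves a regular linear ordinary
differential equation of order six on $r>0$. Therefore $W\equiv0$.
\end{proof}

For $\gamma>0$ we introduce
\[
G=(4\pi\gamma)^{-3/2}e^{-|y|^2/4\gamma},\qquad\KK=(1-\Pi)(GE).
\]
Both are annihilated by the formal adjoint of $\LL$. Scaling and the formula for the
Oseen tensor give
\begin{equation}\label{kern}
|\KK|\le C(r+\sqrt\gamma)^{-3},\qquad
\KK\to-\frac1{4\pi}e[r^{-3}]\quad\text{for $y\neq0$, as }\gamma\to0 .
\end{equation}
With $\mu$ as in \eqref{mu}, let
$\Phi(\Sigma,\mathbf t)=\Sigma-2\mu(y,q_\Sigma,\mathbf t)\LL e_\Sigma$.

\begin{proposition}\label{prop}
There are small $\eta,\gamma>0$ and a zero
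$(\Sigma_*,\mathbf t_*)\in\mathcal H^8\times\R^l$ of $\Phi$, with $|\mathbf t_*|$
small, at which $\Phi'$ maps $\mathcal H^8\times\R^l$ onto $\mathcal H^8$. The
fields $q_*=q_{\Sigma_*}$ and $U_*=U_{\Sigma_*}$ satisfy
\[
q_*\in\mathcal U,\qquad\int\Sigma_*\ne0,\qquad
c_2:=\int\KK:\big(D(U_*)q_*+q_*D(U_*)\big)>0 .
\]
\end{proposition}

\begin{proof}
Let first $\gamma=0$, and work in $\mathcal H^0\times\R^l$. The norm of
$\mathcal H^0$ controls $e_\Sigma$ in $L^\infty$ and $\nabla e_\Sigma$ in $L^6$. The
support of $\chi_\eta$ has measure $O(\eta^2)$. Hence, as $\eta\to0$, $\Phi$
converges in $C^1$ near $(\Sigma_0,0)$ to the map obtained by setting
$\chi_\eta=0$. The derivative of that map is onto by Lemma \ref{onto}.

On the support of $\chi_\eta$, the function $m_0(\lambda_+(q_0))-\mu_0$ is
$O(\eta^2)$ and its gradient is $O(\eta)$. Thus $\Phi(\Sigma_0,0)=O(\eta^3)$, and
$\Phi$ has a zero $(\Sigma,\mathbf t)$ at distance $O(\eta^3)$ from $(\Sigma_0,0)$,
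at which $\Phi'$ is onto. The same bounds show that
$\mu(y,q_\Sigma(y),\mathbf t)\to\mu_0$ in $W^{1,6}$. The equation
$\Sigma=\mu\Lambda e_\Sigma$ now gives $\Sigma\to\Sigma_0$ in $L^6$, and then in
$W^{1,6}$. So $q_\Sigma\to q_0$ in $L^\infty\cap C^2(\overline B_2)$.

For fixed $\eta$, iteration shows that $\Sigma$ is smooth. In the variable
$\Sigma$, the derivative $\Phi'$ is the identity plus an operator that gains one
derivative. It is therefore also onto $\mathcal H^8$. Since
$\gamma\Delta e_\Sigma=\frac\gamma2\Pi\Sigma$, the map $\Phi$ is smooth in
$(\gamma,\Sigma,\mathbf t)$ with values in $\mathcal H^8$. The implicit function
theorem continues the zero to small $\gamma>0$.

It remains to consider $c_2$. Since $D(U_*)=\LL q_*$,
\[
D(U_*)q_*+q_*D(U_*)=\LL\big(q_*^2-q_*(\infty)^2\big)+2\gamma\,\partial_kq_*\partial_kq_* .
\]
The first term on the right is orthogonal to $\KK$, because
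$q_*-q_*(\infty)=O(r^{-1})$. As $q_*$ is even, $|\nabla q_*|\le C\min(r,r^{-2})$
uniformly. Let $\gamma\to0$ and then $\eta\to0$. By \eqref{kern} and dominated
convergence,
\[
\frac{c_2}{2\gamma}\longrightarrow-\frac1{4\pi}\int e[r^{-3}]:\partial_ke[f]\,\partial_ke[f].
\]
This limit is positive by Lemma \ref{app2}.
\end{proof}

From now on $\eta$ and $\gamma$ are fixed. We define
\begin{equation}\label{xistar}
c_1=\int\KK:\big(\Omega(U_*)q_*-q_*\Omega(U_*)-U_*\cdot\nabla q_*\big),\qquad
\xi_*=-c_1/c_2 .
\end{equation}

\section{Self-Similar Solutions in $3D$}

We now solve \eqref{p1}--\eqref{p3} for small $\delta>0$. All constants in this
section are independent of $\delta$.

\subsection{The linear problem}

Define
\[
\|v\|_{j,n}=\big\|(\delta+|k|)^j\langle k\rangle^{n-j}\hat v(k)\big\|_{L^2},\qquad
[v]_n=\|\nabla v\|_{H^{n-1}}\quad(v\in L^6).
\]
We consider even $S_0$-valued fields $q,F_1$ and odd divergence-free fields $U,F_2$,
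with $q(0)=0$ and $\nabla q,U\in L^6$. For $n=7,8$ put
\begin{align*}
\|(q,U)\|_{X^n}&=\delta^{1/2}\|\Delta q\|_{-1,n}+\|\Delta q\|_{H^n}+[\Lambda q]_n
+\|\nabla U\|_{1,n}+\delta^2\|\Lambda\nabla U\|_{H^{n-2}},\\
\|(F_1,F_2)\|_{Y^n}&=[F_1]_n+\|F_2\|_{-2,n-1}+\|\Lambda F_2\|_{-2,n-3}.
\end{align*}
A function in $W^{1,6}(\R^3)$ is in $L^6$ on every line. Integrating
$\partial_rq=\Lambda q/r$ along rays for $r\ge1$, and using $q(0)=0$ for $r\le1$,
we get
\begin{equation}\label{sup}
\|q\|_{L^\infty}\le C\|(q,U)\|_{X^n}.
\end{equation}

\begin{lemma}\label{lin}
Let $\delta$ be small and $(F_1,F_2)\in Y^n$. There are a unique pair $(q,U)$ with
$\Delta q,\nabla U\in L^2$ and a unique constant matrix $\CC=\CC(F_1,F_2)$ such that
\begin{equation}\label{linsys}
\LL q-D(U)=F_1-\CC,\qquad
\tfrac12\delta^4(1+\Lambda)U-\delta^2\Delta U+2\PP\nabla\cdot\Delta q=F_2 .
\end{equation}
With $\mathsf A=\left(\begin{smallmatrix}\gamma\delta^2&1\\-1&1\end{smallmatrix}\right)$
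and $\mathbf b=(\delta^2\Pi F_1,\ \Delta^{-1}D(F_2))$,
\begin{equation}\label{drift}
\CC=\int G\,(1-\Pi)F_1\,dy+\frac1{(2\pi)^3\delta^2}
\int\big(e^{-\mathsf A|k|^2/\delta^2}\hat{\mathbf b}(k)\big)_1\,dk .
\end{equation}
The last term is bounded by $C\delta^{1/2}\|(F_1,F_2)\|_{Y^n}$. If $\CC=0$, then
$\|(q,U)\|_{X^n}\le C\|(F_1,F_2)\|_{Y^n}$.
\end{lemma}

\begin{proof}
Set $\mathbf v=(v_1,v_2)=(\Pi\Delta q,\delta^2D(U))$ and $z=(1-\Pi)\Delta q$.
Applying $\Delta$ to the first equation and $D$ to the second gives
\begin{equation}\label{vz}
\delta^2(1+\tfrac12\Lambda)\mathbf v=\Delta(\mathsf A\mathbf v+\mathbf b),\qquad
(1+\tfrac12\Lambda)z=\Delta\big(\gamma z+(1-\Pi)F_1\big).
\end{equation}
In Fourier variables these are ordinary differential equations along the rays
$k=\varrho\omega$, $|\omega|=1$. The eigenvalues of $\mathsf A$ tend to
$e^{\pm i\pi/3}$, so $|e^{-t\mathsf A}|\le Ce^{-t/4}$. Nonzero homogeneous solutions
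grow exponentially. The only other possibility is
\begin{equation}\label{ray}
\varrho\,\hat{\mathbf v}(\varrho\omega)=-\int_0^\infty e^{-t\mathsf A}\,
\varrho_t\,\hat{\mathbf b}(\varrho_t\omega)\,dt,\qquad
\varrho_t=(\varrho^2+\delta^2t)^{1/2}.
\end{equation}
The same formula gives $z$, with $(\delta,\mathsf A,\mathbf b)$ replaced by
$(1,\gamma,(1-\Pi)F_1)$.

\medskip\noindent\textbf{Estimates.} For $j=-1,0,1$ and $m\ge1$ we claim that
\begin{equation}\label{schur}
\|\mathbf v\|_{j,m}\le C\|\nabla\mathbf b\|_{j-1,m-1},\qquad
\|\Lambda\mathbf v\|_{j,m}\le C\|(\nabla\mathbf b,\Lambda\nabla\mathbf b)\|_{j-1,m-1}.
\end{equation}
Use the variables $x=\varrho/\delta$ and $x'=\varrho_t/\delta$, and include the
weights in the kernel. Then \eqref{ray} is an operator on $L^2(0,\infty)$ with kernel
bounded by
\[
C(1+x')(1+x'-x)\,e^{-(x'^2-x^2)/4}\,1_{x<x'} .
\]
Its integrals in $x$ and in $x'$ are bounded, so Schur's test gives the first
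estimate. The second follows by differentiating \eqref{ray}, since
$0\le\varrho\partial_\varrho\varrho_t\le\varrho_t$.

For $z$ this gives $\|z\|_{H^n}\le C[F_1]_n$. By the Cauchy--Schwarz inequality,
also $\varrho\|\hat z(\varrho\,\cdot)\|_{L^2(S^2)}\le C[F_1]_n$ for $\varrho\le1$.
Hence $\|z\|_{-1,n}\le C\delta^{-1/2}[F_1]_n$.

If $F_2=0$, then \eqref{schur} gives $\|\mathbf v\|_{1,n}\le C\delta^2[F_1]_n$. This
bounds $\|v_1\|_{-1,n}$ and $\|D(U)\|_{1,n}$ by $C[F_1]_n$. The equation for $v_2$
then bounds $\|\Lambda v_2\|_{H^{n-2}}$.

If $F_1=0$, then \eqref{schur} bounds
$\|\mathbf v\|_{-1,n}+\|\Lambda\mathbf v\|_{-1,n-2}$ by $C\|(0,F_2)\|_{Y^n}$. To
bound $\|D(U)\|_{1,n}$, use $D(U)=\delta^{-2}v_2$ for $|k|\le\delta$, and
$\Delta D(U)=(1+\LL)v_1$ for $|k|\ge\delta$.

\medskip\noindent\textbf{The constant.} Recover $(q,U)$ from $\mathbf v$ and $z$.
The second equation in \eqref{linsys} holds, since the difference of its two sides
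is odd, has zero symmetric gradient, and grows sublinearly. The field
$\LL q-D(U)-F_1$ is harmonic and grows sublinearly, so it is a constant $-\CC$.
Pairing with $G$ gives $\CC=\int G(D(U)+F_1)$. By \eqref{vz},
\[
\varrho^2e^{-\gamma\varrho^2}\big(D(U)+\Pi F_1\big)^\wedge
=\tfrac12\partial_\varrho\big(\varrho\,e^{-\gamma\varrho^2}\hat v_1\big).
\]
Integrating this identity and using \eqref{ray} at $\varrho=0$ gives \eqref{drift}.
The last term in \eqref{drift} is at most
\[
C\int e^{-|k|^2/4\delta^2}\big(|\hat F_1|+\delta^{-2}|k|^{-1}|\hat F_2|\big)dk
\le C\delta^{1/2}\|(F_1,F_2)\|_{Y^n}.
\]
Finally, if $\CC=0$, then $\Lambda q=2(D(U)+\gamma\Delta q+F_1)$, which bounds
$[\Lambda q]_n$.
\end{proof}

The matrix $\CC$ is the drift described in the Introduction. Let $X$ be the Hilbert
space of equivariant pairs for which
$\|(q,U)\|_{X^8}+\sum_i\|J_i(q,U)\|_{X^7}$ is finite, and define $Y$ in the same way.
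The system \eqref{linsys} commutes with rotations. Hence the final estimate of
Lemma \ref{lin} also holds from $Y$ to $X$. On $Y$, the matrix $\CC$ is a multiple of
$E$, and we write $\mathsf c=E:\CC$. The first term of \eqref{drift} contributes
$\int\KK:F_1$ to $\mathsf c$.

\subsection{The nonlinear terms}

\begin{lemma}\label{nonlin}
Let $|\eps|\le1$. Let $(q,U)$ be equivariant, with $\nabla q,U\in L^6$ and $q(0)$
arbitrary. Suppose that
\begin{equation}\label{hyp}
\begin{split}
\|q\|_{L^\infty}&+\|\Delta q\|_{-1,n}+[\Lambda q]_n+\|\nabla U\|_{1,n}\\
&+|\log\delta|^{-1}\big(\|U\|_{L^\infty}+\|\nabla U\|_{L^3}\big)
+\delta^{3/2}\|\Lambda\nabla U\|_{H^{n-2}}\le R
\end{split}
\end{equation}
holds with $n=8$, and holds for each $J_i(q,U)$ with $n=7$. Then
\[
\|(N_1,0)\|_Y\le C_R|\log\delta|,\qquad\|(0,N_2)\|_Y\le C_R .
\]
\end{lemma}

\begin{proof}
The terms are multilinear and commute with rotations. By the Leibniz rule for $J_i$,
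it suffices to estimate them in $Y^n$ when all factors satisfy \eqref{hyp}.

The terms in $\nabla N_1$ have the form $U\nabla^2q$, $\nabla U\nabla q$ or
$\nabla^2U$, multiplied by powers of $q$. Multiplication by $q$ is bounded on $H^m$
for $m\le n$. We have $\|\nabla U\nabla q\|_{L^2}\le\|\nabla U\|_{L^3}\|\nabla q\|_{L^6}$.
After any further differentiation, one factor is in $L^2$ and the others are bounded.
This proves the first estimate.

For $N_2$, the same product rules control the frequencies $|k|\ge1$, so we consider
low frequencies. For the convective term, Sobolev's inequality gives
$\|\Lambda U\|_{L^6}\le C\delta^{-3/2}$. Hence $U\cdot\nabla U$ and
$\Lambda(U\cdot\nabla U)$ are $O(\delta^{-3/2}|\log\delta|)$ in $L^2$. The weight
costs $\delta^{-2}$, and the coefficient is $\delta^4$.

In the other terms, $\Lambda$ either reproduces the term or replaces one factor $q$
by $\Lambda q$. Both $q$ and $\Lambda q$ are bounded, and their Laplacians are bounded
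in $\|\cdot\|_{-1,n-2}$. We use only these properties. Split such a factor as
$q=q_\flat+q_\sharp$ at frequency $\delta$. Then
\[
\|\nabla q_\sharp\|_{H^1}\le C,\qquad
\|\Delta q_\flat\|_{L^2}+\|\nabla q_\flat\|_{L^6}+\|\nabla q_\flat\|_{L^\infty}\le C\delta .
\]
It follows that $\|\phi\nabla q\|_{L^2}\le C\|(\delta+|\nabla|)\phi\|_{L^2}$. So
multiplication by $q$ is bounded for this norm and for its dual norm. This controls
$\nabla\cdot(\MM(q)^*\Delta q)$.

It remains to treat $\Delta q:\nabla q'+\Delta q':\nabla q$ for two such factors. Up
to a gradient it equals $\nabla\cdot(\nabla q\odot\nabla q'+\nabla q'\odot\nabla q)$.
Test it with a divergence-free $\phi$ satisfying
$\|(\delta+|\nabla|)^2\phi\|_{L^2}\le1$. Then
\[
\|\nabla\phi\|_{L^6}+\delta^{1/2}\|\nabla\phi\|_{L^3}+\delta^{3/2}\|\phi\|_{L^3}\le C .
\]
For the $\sharp\sharp$ part use the divergence form and H\"older's inequality with
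exponents $(2,3,6)$. For the $\sharp\flat$ parts use it with exponents $(2,6,3)$. For
the $\flat\flat$ part use the original form with exponents $(2,6,3)$. The results are
$O(1)$, $O(\delta^{1/2})$ and $O(\delta^{1/2})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

Fix $\xi\notin\{0,\xi_*\}$, and let $c_\xi=c_1+\xi c_2\neq0$. By \eqref{scal},
$\delta$ is small when $\Gamma^2L/\lambda$ is small. Put
\[
c_0=-\frac1{20\sqrt3\,\pi^{3/2}}\int E:\Sigma_*\ne0,\qquad
\eps_0=-\frac{c_0}{c_\xi}\,\delta .
\]
Let $\mathcal R$ be a bounded right inverse of $\Phi'(\Sigma_*,\mathbf t_*)$. Our
unknowns are $\zeta\in\mathcal H^8$, $(\tilde q,\tilde U)\in X$ and $\eps\in\R$, in
the set
\begin{equation}\label{ball}
\|\zeta\|_{H^8}\le\delta^{1/3},\qquad\|(\tilde q,\tilde U)\|_X\le C_*\delta^{1/2},\qquad
|\eps-\eps_0|\le\tfrac12|\eps_0| .
\end{equation}
The constant $C_*$ is chosen below. All $o(\cdot)$ terms refer to $\delta\to0$ and
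are uniform on this set.

\medskip\noindent\textbf{The approximate solution.} Set
$(\Sigma,\mathbf t)=(\Sigma_*,\mathbf t_*)+\mathcal R\zeta$. Let $e^\delta$ be
obtained from $e_\Sigma$ by a smooth radial Fourier cut-off at scale $\delta$, equal
to $0$ for $|k|\le\delta$ and to $1$ for $|k|\ge2\delta$. Let $U^\delta$ be the
decaying divergence-free field with $D(U^\delta)=\LL e^\delta$. Define
\begin{gather*}
q=KE+e^\delta-e^\delta(0)+\tilde q,\qquad U=U^\delta+\tilde U,\\
N_0=\PP\nabla\cdot(\Sigma-2\Delta e^\delta)+\delta^2\Delta U^\delta
-\tfrac12\delta^4(1+\Lambda)U^\delta .
\end{gather*}
Since $\Sigma$ has compact support, for $|k|\le1$ we have
\[
|\widehat{e^\delta}|\le C|k|^{-2}1_{|k|\ge\delta},\qquad
|\widehat{U^\delta}|\le C|k|^{-3}1_{|k|\ge\delta},\qquad
|\hat N_0|\le\frac{C\delta^2}{\delta+|k|}.
\]
These bounds persist after applying $\Lambda$ and $J_i$. At frequencies $|k|\ge1$,
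each of these operators costs one derivative of $\Sigma$. Therefore
\begin{equation}\label{res}
\|(0,N_0)\|_Y\le C_0\delta^{1/2},
\end{equation}
with $C_0$ independent of $C_*$, and $(e^\delta,U^\delta)$ satisfies \eqref{hyp}. So
does $(\tilde q,\tilde U)$, by \eqref{sup}, \eqref{ball} and
\[
\|\tilde U\|_{L^\infty}+\|\nabla\tilde U\|_{L^3}
\le C\|\nabla\tilde U\|_{L^2}^{1/2}\|\nabla^2\tilde U\|_{L^2}^{1/2}\le C .
\]
The same holds for the $J_i$ derivatives. Hence Lemma \ref{nonlin} applies to
$(q,U)$. The same bounds give
\begin{equation}\label{close}
\|q-q_\Sigma\|_{L^\infty}+\|\Delta(q-q_\Sigma)\|_{H^8}+[\nabla(U-U_\Sigma)]_8
\le C\delta^{1/2}.
\end{equation}

\medskip\noindent\textbf{The drift.} The pair $(e^\delta-e^\delta(0),U^\delta)$ solves
\eqref{linsys} with data $(0,\PP\nabla\cdot\Sigma-N_0)$ and zero constant. By
uniqueness, $\CC(0,N_0)=\CC(0,\PP\nabla\cdot\Sigma)$. For the latter data,
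$\mathbf b=(0,\frac12\Pi\Sigma)$. Substituting $k=\delta k'$ in \eqref{drift}, we find
\[
\mathsf c(0,N_0)=\frac{\pi^{3/2}\delta}{(2\pi)^3}\,(\mathsf A^{-3/2})_{12}\,
\frac15\int E:\Sigma+O(\delta^2)=c_0\delta+o(\delta),
\]
because $(\mathsf A^{-3/2})_{12}\to-2/\sqrt3$.

Next, $\KK\in L^{6/5}$, and since $U(0)=0$, Hardy's inequality gives
\[
\int|\KK||U||\nabla q|\le C\|r^{-2}U\|_{L^2}\|r^{-1}\nabla q\|_{L^2}
\le C\|\nabla^2U\|_{L^2}\|\nabla^2q\|_{L^2}.
\]
Thus $\int\KK:N_1$ is continuous for the norms in \eqref{close}, and it equals
$c_\xi+o(1)$. By Lemmas \ref{lin} and \ref{nonlin}, the rest of
$\mathsf c(N_1,N_2)$ is $O(\delta^{1/2}|\log\delta|)$. Altogether
\begin{equation}\label{total}
\mathsf d:=\mathsf c(\eps N_1,N_0+\eps N_2)=c_0\delta+c_\xi\eps+o(\delta).
\end{equation}
Also $\mathsf c(GE,0)=\|\KK\|_{L^2}^2+O(\delta^{1/2})$ is bounded away from zero.
Hence $\omega_0=\mathsf d/\mathsf c(GE,0)$ is $O(\delta)$.

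\medskip\noindent\textbf{The fixed point.} Let $(\tilde q',\tilde U')$ solve
\eqref{linsys} with data $(\eps N_1-\omega_0GE,\ N_0+\eps N_2)$. For these data
$\CC=0$. Define also
\[
\zeta'=\zeta-\big(\Sigma-2\mu(y,q,\mathbf t)D(U)\big),\qquad
\eps'=\eps-\mathsf d/c_\xi .
\]
By Lemmas \ref{lin} and \ref{nonlin} and \eqref{res},
$\|(\tilde q',\tilde U')\|_X\le CC_0\delta^{1/2}+O(\delta|\log\delta|)$. We choose
$C_*=2CC_0$. By \eqref{close},
$\zeta'=\zeta-\Phi(\Sigma,\mathbf t)+O(\delta^{1/2})=O(\delta^{2/3}+\delta^{1/2})$ in
$H^8$. By \eqref{total}, $\eps'=\eps_0+o(\delta)$. So for small $\delta$ this map
sends the set \eqref{ball} into itself.

The set is convex, and it is compact and metrizable in the weak topology. Along a
weakly convergent sequence, the nonlinear terms are bounded in $Y$ or
$\mathcal H^8$. They converge in distributions by Rellich's theorem, and therefore
converge weakly. Thus the map is weakly continuous. It has a fixed point by the
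Schauder--Tychonoff theorem. At the fixed point $\mathsf d=\omega_0=0$, and $(q,U)$
solves \eqref{p1}--\eqref{p3} with $\mu=\mu(y,q,\mathbf t)$ and $\eps\ne0$.

\medskip\noindent\textbf{Regularity and conclusion.} We have
$(q,U)\in H^{10}_{loc}\times H^9_{loc}$. Use \eqref{p1} to eliminate $\Delta q$ from
the divergence terms in \eqref{p2}. This gives a Stokes system for $U$ with the
coercive quadratic form
\[
2(\delta^2+\mu)|D(U)|^2+2\gamma^{-1}|D(U)+\eps\MM(q)\nabla U|^2 .
\]
If $(q,U)\in H^{m+1}_{loc}\times H^m_{loc}$ with $m\geq9$, the right-hand side of this
system is in $H^{m-1}_{loc}$. So $U\in H^{m+1}_{loc}$, and \eqref{p1} gives
$q\in H^{m+2}_{loc}$. Hence the solution is smooth.

By \eqref{close}, $q\in\mathcal U$, and $q$ and $U$ are nonconstant. Lemma \ref{law}
provides $\hat\nu$. We set
$\nu(Q)=\frac{\lambda\alpha^2\gamma}{2\Gamma}\hat\nu(Q/\eps\alpha)$ and define
$\bar U,\bar Q$ by \eqref{scal}. Then $\|\bar Q\|_{L^\infty}\le C|\eps|\le C\delta$.
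Finally, every tensor field $v$ satisfies
$r|\nabla v|\le C(|\Lambda v|+\sum_i|J_iv|+|v|)$. Applied to $\nabla U$, $\nabla^2q$
and their derivatives, this gives \eqref{class}. \qed

\section{Blow-up in the Periodic Domain}

We place the singular time at $t=0$. Use the variables $s=-\log(-t)$,
$y=x/\sqrt{-t}$ and $v=\sqrt{-t}\,u$. The domain becomes the torus
$\T_s=e^{s/2}\T^3$, which we identify with a cube centred at $0$. The derivative in
$s$ at fixed $x$ is $\mathcal D=\partial_s+\frac12\Lambda$. With
$\tilde H=L\Delta Q+e^{-s}H_B(Q)$, the system reads
\begin{equation}\label{ss}
\begin{aligned}
(\mathcal D+\tfrac12)v+v\cdot\nabla v+\nabla p
&=\nabla\cdot\big(2\nu(Q)D(v)-\lambda\BB(Q)^*\tilde H\big)-\lambda L\Delta Q:\nabla Q,\\
\mathcal DQ+v\cdot\nabla Q&=\BB(Q)\nabla v+\Gamma\tilde H .
\end{aligned}
\end{equation}

\subsection{Higher-order energy inequality}

Let $\chi(x)$ be a radial cut-off with values in $[0,1]$, equal to $1$ for
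$|x|\le\frac18$ and supported in $|x|<\frac14$. Note that $\mathcal D\chi=0$. Put
\[
Q_a=\chi\bar Q,\qquad v_a=\chi\bar U-z,\qquad
z=\nabla\Delta^{-1}(\bar U\cdot\nabla\chi),\qquad V_a=(v_a,\nabla Q_a).
\]
By \eqref{class} and Sobolev's inequality on dyadic annuli,
$|\bar V|\le C\langle y\rangle^{-1/2}$ and $|\nabla^j\bar V|\le C\langle y\rangle^{-1}$
for $1\le j\le5$. Also $\|\nabla z\|_{L^2}\to0$ and
$\|\nabla^2z\|_{H^6}\le Ce^{-s/2}$. Thus
$\|z\|_{L^\infty}+\|\nabla z\|_{L^3}\le Ce^{-s/4}$. It follows that $V_a$ obeys the
same pointwise bounds as $\bar V$, and
\begin{equation}\label{tail}
\begin{gathered}
\|V_a\|_{L^6}+\|\nabla V_a\|_{H^5}+\|\langle y\rangle\nabla^2V_a\|_{H^4}\le C,\\
\lim_{R\to\infty}\limsup_{s\to\infty}\|\nabla V_a\|_{H^5(|y|>R)}=0 .
\end{gathered}
\end{equation}

The pair $(v_a,Q_a)$ solves \eqref{ss} without the bulk terms, up to errors
$\mathcal E_1,\mathcal E_2$ with
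\begin{equation}\label{err}
\|\mathcal E_1\|_{H^2}+\|\nabla\mathcal E_2\|_{H^2}+\|\mathcal E_2\|_{L^\infty}
\le Ce^{-s/4}.
\end{equation}
To see this, subtract $\chi$ times the profile equations. The term
$(\mathcal D+\frac12)z$ is a gradient, and the other terms containing $z$ are covered
by the bounds above. The remaining terms are supported where $|y|\sim e^{s/2}$.
There $\bar V,V_a=O(e^{-s/4})$, and $\nabla^2\bar V,\nabla^2V_a=O(e^{-s/2})$ in $H^4$.
Finally, the pressure $\bar p$ of the profile is a singular integral of a stress in
$H^2+W^{2,3}$. So $\|\bar p\nabla\chi\|_{H^2}\le Ce^{-s/4}$.

Write $w=(w_1,w_2)=(v-v_a,Q-Q_a)$ and $W=(w_1,\nabla w_2)$. We consider velocities of
zero mean, a condition preserved by the flow. Define
\[
\|w\|^2=\sum_{1\le|\beta|\le3}\big(\|\partial^\beta w_1\|_{L^2}^2
+\lambda L\|\partial^\beta\nabla w_2\|_{L^2}^2\big)+\|w_2\|_{L^2(B_1)}^2 .
\]
Uniformly in $s$, the Sobolev and Morrey inequalities give
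\begin{equation}\label{emb}
\|W\|_{L^6}+\|W\|_{W^{1,\infty}}+\|\langle y\rangle^{-1/2}w_2\|_{L^\infty}\le C\|w\| .
\end{equation}

\begin{lemma}\label{energy}
There are constants $C,R$ such that, as long as $s\ge C$, $\|w\|\le C^{-1}$ and
$\|w_2\|_{L^\infty}\le1$,
\begin{gather}
\frac d{ds}\|w\|^2+\frac25\|w\|^2+C^{-1}\|\nabla^2W\|_{H^2}^2
\le C\|w\|_{L^2(B_R)}^2+Ce^{-s/2},\label{en}\\
\|\mathcal Dw_2\|_{L^\infty}\le C\|w\|+Ce^{-s/4}.\label{linf}
\end{gather}
\end{lemma}

\begin{proof}
The perturbation satisfies
\begin{align*}
(\mathcal D+\tfrac12)w_1+\nabla p
&=\nabla\cdot\big(2\nu(Q)D(w_1)-\lambda L\BB(Q)^*\Delta w_2\big)+R_1,\\
\mathcal Dw_2&=\BB(Q)\nabla w_1+\Gamma L\Delta w_2+R_2,
\end{align*}
where
\[
R_2=(\BB(Q)-\BB(Q_a))\nabla v_a-v\cdot\nabla w_2-w_1\cdot\nabla Q_a
+\Gamma e^{-s}H_B(Q)-\mathcal E_2 .
\]
Estimate \eqref{linf} follows from \eqref{err}, \eqref{emb} and the decay of
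$\nabla v_a$.

The bulk terms contribute $O(e^{-s/2})$ to $R_1$ and $\nabla R_2$ in $H^2$, because
$\|\nabla Q\|_{L^2}\le Ce^{s/2}\|\nabla Q\|_{L^6}$. Apart from these terms and the
errors \eqref{err}, $R_1$ and $\nabla R_2$ are sums of smooth functions of $(Q,Q_a)$
multiplied by
\[
V_a\nabla W,\qquad W\nabla V_a,\qquad w_2\nabla^2V_a,\qquad w_2V_a\nabla V_a,\qquad
W\nabla W .
\]
Fix $\epsilon>0$. Take $R$ and $s$ large and $\|w\|$ small. By \eqref{tail},
\eqref{emb} and the pointwise bounds, these products have $H^2$ norm at most
$\epsilon\|w\|$ outside $B_R$. Inside $B_R$ we interpolate. This gives
\begin{equation}\label{rem}
\|R_1\|_{H^2}+\|\nabla R_2\|_{H^2}\le\epsilon\|w\|+\epsilon\|\nabla^2W\|_{H^2}
+C_\epsilon\|w\|_{L^2(B_R)}+Ce^{-s/4}.
\end{equation}
For $|\beta|\le3$, consider the commutators of $\partial^\beta$ with $\nu(Q)$,
$\BB(Q)$ and $\BB(Q)^*$, applied to $\nabla W$. They consist of the same products with
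at most two further derivatives. So their $L^2$ norms also satisfy \eqref{rem}.

Now apply $\partial^\beta$ with $1\le|\beta|\le3$, and test with $\partial^\beta w_1$
and $-\lambda L\Delta\partial^\beta w_2$. The leading terms in $\BB$ and $\BB^*$
cancel. The viscous and diffusive terms control $\|\nabla^2W\|_{H^2}^2$, by Korn's
inequality. The scaling terms and the expansion of $\T_s$ give the damping coefficient
$\frac{|\beta|+1}2-\frac34\ge\frac14$. After one integration by parts in the term with
$R_1$, all other terms are bounded by $C\|\nabla^2W\|_{H^2}$ times the right-hand side
of \eqref{rem}. Finally, \eqref{linf} gives
$\frac d{ds}\|w_2\|_{L^2(B_1)}^2\le C\|w_2\|_{L^2(B_1)}(\|w\|+e^{-s/4})$. For small
$\epsilon$, Young's inequality yields \eqref{en}.
\end{proof}

\subsection{Reduction to finitely many modes}

Let $\mathcal X$ be the Hilbert space of pairs $w$ on $\R^3$ with $\nabla\cdot w_1=0$,
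$W\in L^6$ and $\|w\|<\infty$. Smooth compactly supported pairs are dense in it. For
constant $w_2$, this holds because a cut-off at radius $R$ has $\dot H^2$ norm
$O(R^{-1/2})$.

Linearize \eqref{ss}, without the bulk terms, at $(\bar U,\bar Q)$. The proof of
Lemma \ref{energy} gives \eqref{en} for this linear system, without the term
$Ce^{-s/2}$. By the energy method, the system defines a semigroup $\mathsf S(s)$ on
$\mathcal X$. The map $w\mapsto\mathsf S(\cdot)w$ is compact from $\mathcal X$ to
$L^2((0,1)\times B_R)$, by the Aubin--Lions lemma. Integrating \eqref{en}, we see that
$\mathsf S(1)^*\mathsf S(1)$ is bounded above by $e^{-2/5}$ plus a compact operator.
Hence the essential spectral radius of $\mathsf S(1)$ is at most $e^{-1/5}$.

Choose $e^{-1/5}<\vartheta_0<\vartheta<1$ so that $\mathsf S(1)$ has no spectrum with
modulus in $[\vartheta_0,\vartheta]$. Let $\pi$ be the spectral projection for the
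part with modulus larger than $\vartheta$. Its range $\mathcal X_u$ has finite
dimension, and we write $|\cdot|$ for the norm on it. For integers $N\ge1$ and
$0\le s\le N$,
\begin{equation}\label{dich}
\|\mathsf S(s)w\|\le C\vartheta_0^s\|w\|+C\vartheta^{s-N}|\pi\mathsf S(N)w| ,
\end{equation}
with $C$ independent of $N$. For large $N$, the map
$\mathsf M=\vartheta^{-N}\mathsf S(N)$ satisfies $|\mathsf M\mathbf a|\ge3|\mathbf a|$
on $\mathcal X_u$.

The components of $\pi w$ are inner products of $w$ with fixed elements of
$\mathcal X$. Restricting these integrals to the cube $\T_s$ defines $\pi w$ for
periodic $w$, with a uniform bound. By density, there is a linear map $\iota$ from
$\mathcal X_u$ into the smooth compactly supported pairs with
$\pi\iota=\mathrm{id}$.

\begin{lemma}\label{step}
There are $C_1\ge\|\iota\|$ and a large integer $N$ such that the following holds for
all large $s$. Suppose $\|w(s)\|\le C_1\vartheta^s$ and
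$\|w_2(s)\|_{L^\infty}\le\frac12$. Then the solution exists on $[s,s+N]$, satisfies
$\|w\|\le C\vartheta^s$ there, and
\begin{align}
|\pi w(s+N)-\mathsf S(N)\pi w(s)|&\le\tfrac12\vartheta^{s+N},\label{s1}\\
\|w(s+N)\|&\le\tfrac12C_1\big(\vartheta^{s+N}+|\pi w(s+N)|\big).\label{s2}
\end{align}
\end{lemma}

\begin{proof}
Note that $e^{-s/4}=o(\vartheta^s)$. For fixed $C_1$ and $N$, existence and the bound
$\|w\|\le C\vartheta^s$ follow from Lemma \ref{energy}, Gronwall's inequality and the
continuation criterion of Section 2.2.

Take any sequence of such solutions $w^n$, with starting times $s_n\to\infty$. Put
$\tilde w^n(s)=\vartheta^{-s_n}w^n(s_n+s)$ for $0\le s\le N$. By Lemma \ref{energy}
and the equations, $\partial_s\tilde w^n$ is bounded in $L^2(0,N;L^2_{loc})$. So a
subsequence converges in $C([0,N];L^2_{loc})$. At each time, the derivatives that
appear in the norm converge weakly in $L^2(\R^3)$, after extension by zero. The
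errors, the bulk terms and the quadratic terms disappear in the limit. By uniqueness
for the linear system, the limit is $\mathsf S(s)w^\infty$, with
$\|w^\infty\|\le C_1$. Moreover $\pi\tilde w^n(s)\to\pi\mathsf S(s)w^\infty$. This
proves \eqref{s1} for large $s$.

Next, integrate \eqref{en} and use \eqref{dich}. Since
$\vartheta>\vartheta_0>e^{-1/5}$,
\[
\limsup_n\|\tilde w^n(N)\|^2\le C\int_0^Ne^{-\frac25(N-s)}\|\mathsf S(s)w^\infty\|^2ds
\le C_2^2\big(C_1\vartheta_0^N+|\pi\mathsf S(N)w^\infty|\big)^2,
\]
where $C_2$ is independent of $C_1$ and $N$. Choose $C_1\ge\max(2C_2,\|\iota\|)$, and
choose $N$ with $C_2\vartheta_0^N\le\frac14\vartheta^N$. Then \eqref{s2} holds for
large $s$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

Take $s_0$ large and put $s_n=s_0+nN$. For $\mathbf a$ in the closed unit ball of
$\mathcal X_u$, solve \eqref{ss} with $w(s_0)=\vartheta^{s_0}\iota\mathbf a$. These
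data are smooth and periodic. Put $\mathbf a_n=\vartheta^{-s_n}\pi w(s_n)$, so that
$\mathbf a_0=\mathbf a$.

Suppose $|\mathbf a_j|\le1$ for all $j\le n$. By induction, using \eqref{s2} and
integrating \eqref{linf} at fixed $x$, we get $\|w(s_j)\|\le C_1\vartheta^{s_j}$ for
$j\le n$, and
\begin{equation}\label{final}
\|w(s)\|\le C\vartheta^s,\qquad\|w_2(s)\|_{L^\infty}\le C\vartheta^{s_0}
\end{equation}
for $s_0\le s\le s_{n+1}$. So $\mathbf a_{n+1}$ is defined and depends continuously on
$\mathbf a$. By \eqref{s1}, $|\mathbf a_{n+1}-\mathsf M\mathbf a_n|\le\frac12$.

Let $\mathcal O_n$ be the open set of those $\mathbf a$ with $|\mathbf a_j|<1$ for all
$j\le n$. If $|\mathbf a_{j+1}|\le1$, then $|\mathbf a_j|\le\frac12$. Hence
$\overline{\mathcal O}_{n+1}\subset\mathcal O_n$, and $|\mathbf a_n|=1$ on
$\partial\mathcal O_n$. By excision and a linear homotopy,
\[
\deg(\mathbf a_{n+1},\mathcal O_{n+1},0)=\deg(\mathbf a_{n+1},\mathcal O_n,0)
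=\deg(\mathsf M\mathbf a_n,\mathcal O_n,0)=\pm\deg(\mathbf a_n,\mathcal O_n,0).
\]
All these degrees are therefore $\pm1$. The compact sets $\overline{\mathcal O}_n$
are nonempty and nested, so they have a common point $\mathbf a$. The corresponding
solution satisfies \eqref{final} for all $s\ge s_0$.

Translate time so that this solution starts at $t=0$. It is then smooth on $[0,T)$
with $T=e^{-s_0}$. For $s_0$ large, \eqref{final} gives
$|Q|\le2\|\bar Q\|_{L^\infty}$. By \eqref{emb} and \eqref{final}, $(v,Q)$ converges
locally uniformly to $(\bar U,\bar Q)$. The three quantities in the theorem converge
to $\|\bar U\|_{L^\infty}$, $\|\nabla\bar Q\|_{L^\infty}$ and
$\|\nabla\bar U\|_{L^2}^2+\lambda L^2\|\Delta\bar Q\|_{L^2}^2$, which are positive.
Since $\bar Q$ is not constant, $Q$ has no limit at $(0,T)$. \qed

\section{Appendix}

We use the notation of Section 3.2, and put $Y=3\kappa-1$ and
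$Z=\cos\theta\sin\theta$. In the spherical frame, the nonzero components of $e=e[f]$
are
\begin{equation}\label{comp}
\begin{gathered}
e_{rr}=3(f+g)Y,\qquad e_{\varphi\varphi}=-3(f+\kappa g),\qquad
e_{\theta\theta}=-e_{rr}-e_{\varphi\varphi},\\
e_{r\theta}=-\tfrac32(\dot g+3g+6f)Z .
\end{gathered}
\end{equation}
All spherical means below are computed from $Z^2=\kappa(1-\kappa)$ and the fact that
$\kappa^j$ has mean $1/(2j+1)$.

\begin{lemma}\label{app1}
Let $\mu$ be radial and $M=r^2\mu/2$. Then $\nabla\cdot(2\Delta e[f]-\mu e[g])$ is a
gradient on $r>0$ if and only if \eqref{ode} holds.
\end{lemma}

\begin{proof}
Let $\mathfrak a=\partial^2+3\partial+6$, and let $\phi$ be a radial test function. By
\eqref{comp}, the spherical mean of $e[g]:e[\phi]$ is
\[
\tfrac35\big[\mathfrak ag\,\mathfrak a\phi+18(\dot g+g)(\dot\phi+\phi)
+4(\dot g+3g)(\dot\phi+3\phi)\big].
\]
Integration by parts gives
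$\int r^{-2}M\,e[g]:e[\phi]\,dy=\frac{12\pi}5\int e^s\phi\,\mathcal V_Mg\,ds$, where
\[
\mathcal V_Mg=(\partial^2-\partial+4)(M\mathfrak ag)-\partial\big(M(22\dot g+30g)\big)
+8M(\dot g+3g).
\]
In particular $\mathcal V_{r^2}=r^2\partial(\partial+3)(\partial-2)(\partial+5)$. We
also have $\Delta e[f]=e[r^{-2}(\dot g+5g)]$.

The vector field in the statement is a combination of $Ey$ and $(y\cdot Ey)y$ with
radial coefficients. Such a field is a gradient exactly when it is orthogonal to all
$X[\phi]$. The condition is therefore
\[
(\partial-2)(\partial-4)(\partial+1)(\partial+3)(\partial+5)g=\mathcal V_Mg .
\]
The operator on the left equals
$(\partial^2-\partial+4)\big((\partial+1)\mathfrak a-32(\partial+3)\big)+96(\partial+5)$.
The first three equations of \eqref{ode} define $A_0,A_1,A_2$, and the condition
becomes the fourth.
\end{proof}

\begin{lemma}\label{app2}
Let $f$ be as in Lemma \ref{radial}, and let $\psi=g/r$. Then
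\[
-\frac1{4\pi}\int e[r^{-3}]:\partial_ke[f]\,\partial_ke[f]\,dy
=\frac9{35}\int_\R\big(\ddot\psi^2+76\dot\psi^2\big)ds>0 .
\]
\end{lemma}

\begin{proof}
By \eqref{comp}, for a symmetric matrix $N$,
\begin{equation}\label{quad}
r^3e[r^{-3}]:N^2=3Y|N|^2-9Y(N^2)_{rr}-18Z(N^2)_{r\theta}.
\end{equation}
Let $N^r,N^\theta,N^\varphi$ be $r$ times the derivatives of $e[f]$ in the three
directions of the frame. Then $N^r=e[g]$, and the nonzero components of the other two
are
\begin{gather*}
N^\theta_{rr}=3(\dot g-3g)Z,\qquad N^\theta_{\theta\theta}=3(g-\dot g)Z,\qquad
N^\theta_{\varphi\varphi}=6gZ,\\
N^\theta_{r\theta}=\tfrac32\big((4\kappa-1)g-(2\kappa-1)\dot g\big),\\
N^\varphi_{r\varphi}=\tfrac32\big((5\kappa-2)g-\kappa\dot g\big),\qquad
N^\varphi_{\theta\varphi}=-\tfrac32(g+\dot g)Z .
\end{gather*}
For $N^r$, $N^\theta$ and $N^\varphi$, the spherical means of \eqref{quad} are
$-\frac9{35}$ times
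\[
\ddot g^2-12\ddot g\dot g-30\ddot gg+43\dot g^2+42g\dot g,\qquad
32g^2-64g\dot g,\qquad13\dot g^2-30g\dot g+5g^2,
\]
respectively. So the left-hand side in the lemma equals
\[
\frac9{35}\int_\R e^{-2s}\big(\ddot g^2-12\ddot g\dot g-30\ddot gg+56\dot g^2
-52g\dot g+37g^2\big)ds .
\]
Substitute $g=e^s\psi$ and integrate by parts. There are no boundary terms, because
$\psi$ decays exponentially as $s\to\pm\infty$. This gives the stated formula, which
is positive since $\psi\not\equiv0$.
\end{proof}

\end{document}
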